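\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assum}{Assumption}[section]
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\cL}{\mathcal L_\kappa}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Strong coupling limit in a frozen Kolmogorov flow]{Strong coupling limit of a Brownian particle in a frozen 3D Kolmogorov flow}
\author{Claude}
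\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation
$$dX_t=\omega(X_t)\,dt+\sqrt{2\kappa}\,dB_t$$
in $\R^3$ as $\kappa\to0$. The drift $\omega$ is a time-independent, centered, isotropic, divergence-free Gaussian field whose energy spectrum decays like $|p|^{-1-2\alpha}$. Kolmogorov's spectrum corresponds to $\alpha=\frac13$. For $\frac13\le\alpha<\frac12$ we prove that the effective diffusion coefficient stays bounded away from zero. For $\frac14<\alpha<\frac12$ we prove that the quenched law of $X$ converges, without passing to a subsequence. The limit is a Markov process which solves $\dot X=\omega(X)$ and remains random when $\omega$ is given. Neither result involves a small parameter. Both rest on a subelliptic estimate for the generator which is uniform in $\kappa$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The model and motivations}
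A particle carried by a random incompressible flow $\omega$ and subject to molecular noise solves $dX_t=\lambda\omega(X_t)dt+\nu dB_t$. Yang and Yang \cite{YY24} identified the weak coupling limit of this equation when $\omega$ is the curl of the planar Gaussian free field. They noticed that the contribution of the drift to their limit survives if one afterwards lets $\nu\to0$. They also pointed out that in dimension $d\ge3$ the effective coefficient is known only implicitly.

Here we work in dimension three and remove the noise while the flow is kept at full strength. This is the strong coupling limit $\lambda/\nu^2\to\infty$. After a change of time it is the limit $\kappa\to0$ in
\begin{equation}\label{SDE}
dX_t=\omega(X_t)\,dt+\sqrt{2\kappa}\,dB_t,\qquad \cL=\kappa\Delta+\omega\cdot\nabla .
\end{equation}
Two questions about this limit are basic to the theory of turbulent transport.

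The first goes back to Taylor \cite{Tay22} and, for frozen Gaussian fields, to Kraichnan \cite{Kra70}. \emph{Does the effective diffusion coefficient $D(\kappa)$ stay positive as $\kappa\to0$?} This property is called residual diffusivity. For a square integrable stream matrix the general bounds are $\kappa\le D(\kappa)\le\kappa+C/\kappa$, see \cite{AM91}. For smooth short-range flows in the plane the expected answer is negative, with $D(\kappa)\approx\kappa^{3/13}$, see \cite{FP97}. Kesten and Papanicolaou \cite{KP79} obtained diffusion without noise in a weak coupling limit around a dominant mean flow.

The second question arises because turbulent fields are only H\"older continuous, so that $\dot X=\omega(X)$ may have many solutions. \emph{Does the vanishing noise select one law on these solutions, and is that law still random?} The latter property is the spontaneous stochasticity of \cite{BGK98}. For fields that are white in time, the limiting objects were constructed by Le Jan and Raimond \cite{LR02}, and their regularizing effect was studied in \cite{GGM24}. For deterministic H\"older fields selection can fail \cite{CCS23}; see also \cite{AV25}.

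Less is known for frozen random fields. Armstrong, Bou-Rabee and Kuusi \cite{ABK24,ABK26} proved superdiffusive laws whose leading order does not depend on $\kappa$, and H\"older estimates uniform in $\kappa$. Their drifts are distributions of regularity $-1$, or $-1$ plus a small parameter. For continuous random fields, \cite{BBDM26} gives regularity thresholds above which anomalous dissipation is absent in certain ensembles. Closest to our setting is the work of Colombo, Hess-Childs and Rowan \cite{CHR26}. They identify the H\"older exponent $\frac12$ as the uniqueness threshold for the ODE in random fields whose small scales are swept by the large ones. Kolmogorov's exponent $\frac13$ lies below this threshold.

We answer both questions positively for a centered frozen Gaussian field with Kolmogorov's spectrum in $\R^3$.

\subsection{Main results and ideas of proofs}
\begin{assum}
The exponent $\alpha$ lies in $(\frac14,\frac12)$. The function $\rho\in C_c^\infty(B(0,1))$ is radial and has integral one.
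\end{assum}
Let $W_k$, $k\ge0$, be independent $\R^3$-valued white noises on $\R^3$, with joint law $\mathbb P$ and expectation $\E$. Put $\ell_k=2^{-k}$ and
\begin{equation}\label{field}
\psi_k(x)=\ell_k^{\alpha-\frac12}\int\rho\Big(\frac{x-x'}{\ell_k}\Big)W_k(dx'),\qquad \omega_k=\curl\psi_k,\qquad\omega=\sum_{k\ge0}\omega_k .
\end{equation}
The field $\omega$ is centered, Gaussian, stationary, isotropic and divergence-free, with range of dependence $2$. Its energy spectrum is comparable to $|p|^{-1-2\alpha}$ for $|p|\ge1$.

We use the following result of homogenization theory; see \cite{FP96}, \cite[Chapter 11]{KLO12} and \cite{Feh23}. For each $\kappa>0$ there is a solution $u_*$ of $\cL u_*=0$ in $\R^3$ whose gradient is stationary, square integrable and of mean $e_1$. At large scales $\cL$ homogenizes to $D(\kappa)\Delta$, where
\begin{equation}\label{defD}
D(\kappa)=\kappa\,\E|\nabla u_*|^2 .
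\end{equation}

\begin{theorem}\label{thmD}
If $\frac13\le\alpha<\frac12$, then $\inf_{\kappa>0}D(\kappa)>0$.
\end{theorem}

\begin{remark}
In terms of the coupling constant, the effective diffusion coefficient is at least $c\lambda$, whatever the value of $\nu$. We do not prove the matching upper bound.
\end{remark}

Let $\mathbf P^{\kappa}_x$ be the law of \eqref{SDE} started at $x$, for given $\omega$, and let $P^\kappa_t$ be the associated semigroup.

\begin{theorem}\label{thmC}
Let $\frac14<\alpha<\frac12$ and $x\in\R^3$.
\begin{enumerate}
\item[(i)] As $\kappa\to0$, $\mathbf P^\kappa_x$ converges in $\mathbb P$-probability, for the weak topology of laws on $C([0,\infty),\R^3)$, to a law $\mathbf P_x$ which is a function of $\omega$.
\item[(ii)] There is a strongly continuous Markov semigroup $P_t$, depending on $\omega$ and preserving Lebesgue measure, such that $P_t^\kappa f\to P_tf$ in $L^2(\R^3)$, in probability, for all $f\in L^2(\R^3)$ and $t\ge0$. It is the transition semigroup of the limit process for almost every starting point.
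\item[(iii)] Almost surely, $\mathbf P_x$ is carried by solutions of $\dot X=\omega(X)$, and for every $t>0$ the law of $X|_{[0,t]}$ under $\mathbf P_x$ has no atoms.
\end{enumerate}
\end{theorem}

\begin{remark}
By the energy identity and (ii), the dissipation $2\kappa\int_0^t\|\nabla P^\kappa_sf\|^2ds$ of a passive scalar has a limit. It equals $\int\operatorname{Var}_{\mathbf P_x}(f(X_t))\,dx$, which by (iii) does not vanish identically in $f$.
\end{remark}

Near a point where $\omega\neq0$, the coordinate along the flow can serve as time. The particle crosses an eddy of size $r$ in a time of order $r$ and is deflected by $r^{1+\alpha}$. The sum of $r^{-1}$ independent deflections is much larger than $r$ exactly when $\alpha<\frac12$. This is the sweeping mechanism behind the threshold in \cite{CHR26}. The difficulty is that the functions we must control, such as $u_*$, depend on the whole field, because the particle may return many times to the same place. We therefore prove local estimates which hold for \emph{all} functions simultaneously.

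The first is a subelliptic estimate. We write the quadratic form that measures oscillation at a given scale as a forward martingale plus a backward martingale, up to a small error. This is the idea of the decomposition of Lyons and Zheng \cite{LZ88}, which appears in \cite{YY24} as the It\^o trick. Our martingales are driven by the eddies instead of $B$, and they take values in a space of operators.

The second estimate excludes walls, that is, interfaces which the particle cannot cross in the limit. The subelliptic estimate shows that there are few bounded functions with small dissipation. A union bound over them gives regularity above $H^{1/2}$, which no nontrivial indicator function has. Theorem \ref{thmD} then follows by a percolation argument.

For Theorem \ref{thmC}, we translate each eddy by the position at which the particle meets it. This leaves the law of the eddies unchanged. It turns the non-Lipschitz equation $\dot X=\omega(X)$ into a delay equation with a unique solution. We obtain weak convergence for short times, and the subelliptic estimate provides the compactness needed to pass to all times.

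\textbf{Organization of the paper:} Section \ref{s2} collects preliminary facts, and Section \ref{s3} contains the subelliptic estimate. Theorems \ref{thmD} and \ref{thmC} are proved in Sections \ref{s4} and \ref{s5}, which are independent of each other. The appendix deals with the zeros of $\omega$.

\textbf{Notations:} Constants in $\lesssim$ and $O(\cdot)$ never depend on $\kappa$ or on the scale $r$. We write $\|\cdot\|$ for an $L^2$ norm and $\|\cdot\|_E$ for the norm of $L^2(E)$. Points are written $x=(y,z)\in\R^2\times\R$, and $b_\perp$ is the horizontal part of a vector $b$. We set $\D_h=\{|y|<h\}$, $\nabla^\perp=(\partial_{y_2},-\partial_{y_1})$, $\omega_{<k}=\sum_{j<k}\omega_j$ and
$$\sigma=\tfrac12-\alpha .$$
A quantity is \emph{negligible} if it is $O(r^N)$ for every $N$. An event holds \emph{with overwhelming probability} if its complement has negligible probability. For a bilinear form we abbreviate $q(f)=q(f,f)$.

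\section{Preliminaries}\label{s2}
This section records the regularity of the field, puts the generator in parabolic form, and states a martingale inequality.

\subsection{Regular sets}
The fields $\ell_k^{-1-\alpha}\psi_k(\ell_k\,\cdot)$ all have the same law. By Gaussian tail bounds, almost surely each bounded open set $O$ admits a finite $\Lambda$ with
\begin{equation}\label{shell}
\|\nabla^j\psi_k\|_{L^\infty(O)}\le\Lambda(1+k)\,\ell_k^{1+\alpha-j},\qquad k\ge0,\quad0\le j\le3 .
\end{equation}
Thus $\omega$ is locally $\gamma$-H\"older for all $\gamma<\alpha$. Likewise $|\omega(x)|=o(|x|)$ at infinity. Hence \eqref{SDE} has a unique global strong solution \cite{Ver80}. For given $\omega$, the laws $\mathbf P_x^\kappa$ with $\kappa\le1$ and $x$ in a bounded set are tight. The semigroup $P_t^\kappa$ preserves Lebesgue measure, and its adjoint is obtained by changing $\omega$ into $-\omega$.

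\begin{definition}
A bounded open set $O$ is \emph{$\Lambda$-regular} if \eqref{shell} holds and $|\omega|\ge1/\Lambda$ on $O$.
\end{definition}
Every open $O\Subset\{\omega\ne0\}$ is $\Lambda$-regular for some $\Lambda$. Implicit constants may depend on $\Lambda$ and $O$. From $\kappa\Delta u=\cL u-\omega\cdot\nabla u$ we get, for $Q\subset O$ at distance at least $\kappa$ from $\partial O$,
\begin{equation}\label{H2}
\kappa\|\nabla^2u\|_Q\lesssim\|\nabla u\|_O+\|\cL u\|_O .
\end{equation}

\subsection{The generator along the flow}
\begin{lemma}\label{lemred}
Let $O$ be $\Lambda$-regular, $\kappa\le1$, and $b=\sum_{k:\ell_k\ge\kappa}\omega_k$. Suppose that $b_3\gtrsim1$ on an open set $Q\subset O$. For every $u\in H^2_{loc}(O)$ there are $\tilde u$ and a horizontal field $g$ such that, on $Q$,
\begin{equation}\label{red}
b\cdot\nabla\tilde u=\cL u+\dv_yg,\qquad|\tilde u-u|+|g|\lesssim\kappa|\nabla u|,\qquad|\nabla\tilde u|\lesssim|\nabla u|+\kappa|\nabla^2u| .
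\end{equation}
\end{lemma}
\begin{proof}
Let $\psi=\sum_{k:\ell_k<\kappa}\psi_k$. By \eqref{shell}, $|\psi|\lesssim\kappa$, $|\nabla\psi|\lesssim1$ and $|\nabla b|\lesssim\kappa^{-1}$. With $J=\kappa\nabla u+\psi\times\nabla u$ we have $b\cdot\nabla u=\cL u-\dv J$. Since $\dv b=0$, we may take $\tilde u=u+J_3/b_3$ and $g=(J_3/b_3)b-J$.
\end{proof}

\subsection{Operator-valued martingales}
For $p\ge2$ the Schatten class $S^p$ is $2$-uniformly smooth with constant $\sqrt{p-1}$, see \cite{BCL94}. By \cite[Theorem 3.5]{Pin94}, martingale differences $\Delta_n$ with $\|\Delta_n\|_{S^p}\le1$ therefore satisfy
\begin{equation}\label{azuma}
\mathbb P\big(\|\Delta_1+\dots+\Delta_N\|_{S^p}\ge t\sqrt N\big)\le2e^{-t^2/(2(p-1))}.
\end{equation}

\section{Estimates for the generator}\label{s3}
The aim of this section is the following estimate. We first compute the effect of one layer of eddies, and then add up the layers.

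\begin{proposition}\label{propsub}
There is $\beta=\beta(\alpha)\in(0,\frac12)$ with the following property. Let $O'\Subset O$ be bounded open sets, $\Lambda\ge1$ and $\eps_0>0$. There is $C_*$ such that for each $\kappa\le1$, outside an event of probability $\eps_0$, if $O$ is $\Lambda$-regular then
\begin{equation}\label{sub}
\|u\|_{H^\beta}\le C_*\big(\|u\|+\|\cL u\|\big)\qquad\text{for all }u\in H^2(\R^3)\text{ supported in }O'.
\end{equation}
\end{proposition}

\subsection{Decomposition into layers}\label{ss31}
Fix $a\in(0,\sigma/10]$ and a small scale $r=\ell_k$. Set
$$\delta=\frac{a\alpha}4,\qquad\eps=\frac\delta{10},\qquad\gamma=\alpha-\eps,\qquad h=r^a,\qquad R=r^{1-\delta},\qquad\theta=\frac{r^{2+2\alpha}}{R^2}.$$
Then $r\ll R\ll h$ and $r/\theta=r^{2\sigma-2\delta}$. We assume that $\kappa\le r^{2-\sigma}$.

Take a center $x_0$ with $B(x_0,8h)\subset O$ and condition on $(W_j)_{j\ne k}$. Choose positively oriented orthonormal coordinates with origin $x_0$ in which $\omega_{<k}(x_0)=ve_3$, $v\ge0$. Write $B_t=B(x_0,t)$ and $Q=\D_{4h}\times(-4h,4h)$. Given an offset $z_0\in[-2h,-2h+4r)$, let $z_n=z_0+4rn$ for $0\le n\le N$, where $N\asymp h/r$ is maximal with $z_N\le2h$. The $n$-th \emph{layer} is $\{z_n\le z\le z_{n+1}\}$.

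For $n<N$, cover $\D_{5h}\times[z_n+\frac32r,z_n+\frac52r]$ by a single sheet of cubes of side $r$. Restricting the integral \eqref{field} for $\psi_k$ to one cube defines an \emph{eddy}. The eddies are independent and symmetric, and each is supported in the interior of its layer. Let $\mathcal G$ be generated by all the noise other than $W_k$ on these cubes. The field $b$ of Lemma \ref{lemred} splits as
$$b=b^\flat+\sum_n\curl\psi^{(n)},$$
where $b^\flat$ is $\mathcal G$-measurable and $\psi^{(n)}$ is the sum of the eddies of layer $n$.

We replace an eddy by zero if, for some $j\le3$, its $j$-th derivative exceeds $r^{1+\gamma-j}$ somewhere. With overwhelming probability no eddy is replaced. If none is, and $O$ is $\Lambda$-regular, then on $Q$
\begin{equation}\label{flat}
v\asymp1,\qquad|b^\flat-ve_3|\lesssim h^\gamma,\qquad|b^\flat(x)-b^\flat(x')|\lesssim|x-x'|^\gamma,
\end{equation}
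with constants depending only on $\Lambda$. We may therefore \emph{work conditionally on $\mathcal G$, assume \eqref{flat}, and use the truncated eddies}. Then $b$ also satisfies \eqref{flat}.

Let $H_n=L^2(\D_{4h},b_3(y,z_n)dy)$. These spaces do not depend on the eddies. Consider the diffusion
$$dY_z=\frac{b_\perp}{b_3}(Y_z,z)\,dz+\sqrt{\frac{2\kappa}{b_3(Y_z,z)}}\,dB_z,\qquad Y_{z_n}=y .$$
Kill it when it leaves $\D_{4h}$ or when its martingale part exceeds $r^{1+\gamma}h^\gamma$. Define $T_n:H_n\to H_{n+1}$ through its adjoint: $T_n^*f(y)$ is the expectation of $f(Y_{z_{n+1}})$ on survival.

The martingale part has variance $O(r^{2+2\alpha+\sigma})$, so the second killing rule applies with negligible probability. By Schur's test, $T_n$ and $T_n^*$ are negligibly close in norm to the solution operators of
\begin{equation}\label{fb}
b\cdot\nabla f=\kappa\Delta_yf\quad\text{(upwards)},\qquad b\cdot\nabla f=-\kappa\Delta_yf\quad\text{(downwards)},
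\end{equation}
with zero lateral values. Both are contractions, in $L^\infty$ and between the spaces $H_n$. They depend only on the eddies of layer $n$. Moreover $\|T_n1-1\|_{\D_{3h}}$ is negligible. We write $T_{j,i}=T_{j-1}\cdots T_i$.

Fix a radial $\phi\in C_c^\infty(B(0,1))$ with integral one, and set $\phi_R=R^{-3}\phi(\cdot/R)$ and $\phi_R^t(y)=R^{-2}\phi(y/R,t)$. Let $\chi\ge0$ be a smooth cutoff at scale $h$, equal to $1$ on $\D_h$ and supported in $\D_{2h}$. For functions of $y$ define
\begin{align*}
G(f)&=R^2\int_{-1}^1\!\int\chi\,|\nabla\phi_R^t*f|^2\,dy\,dt,\\
\mathcal O(f)&=\sum_{\varrho\in\{2r,3R\}}\varrho^{-2}\int_{\D_\varrho}\|f(\cdot+e)-f\|_{\D_{5h/2}}^2\,de .
\end{align*}
Let $A=\int_{-1}^1\phi_R^t*\phi_R^t\,dt$ and $s_n(y)=\int\psi^{(n)}_3(y,z)\,dz$. The martingales will be built from the forms
$$q_n(f,f')=\iint K_n(y,y')f(y)f'(y')\,dy\,dy',\qquad K_n(y,y')=\nabla^\perp(\chi s_n)(y)\cdot\nabla A(y-y').$$
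The form $q_n$ is centered and vanishes if either argument is constant. Its kernel is supported in $\{y\in\D_{2h},\,|y-y'|\le2R\}$ and satisfies
\begin{equation}\label{Kb}
|\nabla^jK_n|\lesssim r^{1+\gamma-j}R^{-3},\qquad j\le2 .
\end{equation}
After transport through the layer, $q_n$ is no longer centered. Its mean is as follows.

\begin{lemma}\label{lemone}
There is $c_0=c_0(\rho)>0$ such that, for deterministic $f$,
$$\E\,q_n(T_nf)=-\frac{c_0}v\,\theta\,G(f)+\mathcal E_n(f),\qquad|\mathcal E_n(f)|\lesssim\theta r^{2\delta}\|f\|^2 .$$
If $|f|\le1$, then also $|\mathcal E_n(f)|\lesssim\theta r^{2\delta}\mathcal O(f)+r^{10}$.
\end{lemma}
\begin{proof}
Put $m=\nabla^\perp s_n=\int(\curl\psi^{(n)})_\perp\,dz$. Let $Y$ be the endpoint of a surviving path from $y\in\D_{3h}$, and let $y^\flat$ be the endpoint of the integral curve of $b^\flat$ from $(y,z_n)$. Horizontally, both curves stay within $O(rh^\gamma)$ of $y$ and within $O(r^{1+\gamma})$ of each other. We insert these bounds in the equations of the two curves and use \eqref{flat} and $r^{\gamma^2}\le h^\gamma$. This gives
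\begin{equation}\label{disp}
Y=y^\flat+v^{-1}m(y)+O(r^{1+\gamma}h^\gamma).
\end{equation}
Set $w=b_3(y,z_n)/b_3(Y,z_{n+1})$, and define $w^\flat$ in the same way from $y^\flat$. Then $w=w^\flat+O(r^\gamma h^\gamma)$ and $w^\flat=1+O(h^\gamma)$.

The kernel $K^*_n(y,y')$ of $q_n(T_n\cdot,T_n\cdot)$ is the average of $K_n(Y,Y')ww'$ over two independent paths, on their survival. It vanishes unless $y\in\D_{5h/2}$ and $|y-y'|\le3R$. By \eqref{Kb}, \eqref{disp} and Taylor's formula,
$$K_n^*(y,y')=K_n(y^\flat,y'^\flat)w^\flat w'^\flat+\frac1v\big(m(y)\cdot\nabla_y+m(y')\cdot\nabla_{y'}\big)K_n(y,y')+O\big(r^{1+2\gamma}R^{-3}h^\gamma\big).$$
The first term is centered. The last is $O(\theta R^{-2}r^{2\delta})$, because $a\gamma-2\eps-\delta\ge2\delta$. The terms in which $\chi$ is differentiated obey the same bound.

Up to negligible errors from the truncation, $m$ has a stationary covariance matrix $C(y-y')$. It vanishes for $|y-y'|\ge2r$, and $C(0)=c_0r^{2+2\alpha}I$ with $c_0=\frac12\int|\nabla_y\int\rho\,dz|^2dy>0$. Since $\dv m=0$, the mean $\E(m\cdot\nabla)m=\dv\E(m\otimes m)$ is negligible. Hence
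$$\E K_n^*(y,y')=v^{-1}\chi(y)\big(C(0)-C(y-y')\big):\nabla^2A(y-y')+O(\theta R^{-2}r^{2\delta}).$$
The kernel of $R^{-2}G$ is $-\chi(y)\Delta A(y-y')+O(R^{-3}h^{-1})$. So the kernel of $\mathcal E_n$ is bounded by a constant times
$$\theta R^{-2}\big(r^{2\delta}1_{|y-y'|\le3R}+1_{|y-y'|\le2r}\big)1_{\D_{5h/2}}(y).$$
As $r^2/R^2=r^{2\delta}$, Schur's test gives the first claim.

For the second, write $2f(y)f(y')=f(y)^2+f(y')^2-(f(y)-f(y'))^2$. The last term contributes $O(\theta r^{2\delta}\mathcal O(f))$. The contribution of the first two is negligible, because $q_n$ and $G$ annihilate constants and $T_n1-1$ is negligible on $\D_{3h}$.
\end{proof}

Define the centered form $M_n=q_n(T_n\cdot,T_n\cdot)-\E\,q_n(T_n\cdot,T_n\cdot)$. Lemma \ref{lemone} becomes an identity which holds for all $f$ at once:
\begin{equation}\label{LZ}
\frac{c_0}v\,\theta\,G(f)=M_n(f)-q_n(T_nf)+\mathcal E_n(f).
\end{equation}

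We return from $G$ to functions on $\R^3$ through the two bounds
\begin{align}
\|R\nabla_y\phi_R*u\|^2_{B_{h/4}}&\lesssim\int_{-h}^hG(u(\cdot,z))\,dz,\label{hor}\\
\|R\partial_z\phi_R*u\|_{B_{h/4}}&\lesssim h^\gamma\sup_{|e|\le R}\|u(\cdot+e)-u\|_{B_{h/4}}+R\|\cL u\|_{B_h}+\frac\kappa R\|u\|_{B_h}.\label{ver}
\end{align}
The first is the Cauchy--Schwarz inequality. For the second, convolve the identity
$$v\partial_zu=\cL u-\kappa\Delta u-\dv\big((\omega-ve_3)(u-c)\big)$$
with $\phi_R$, and take $c=u(x)$ when evaluating at $x$.

\subsection{Proof of Proposition \ref{propsub}}
\begin{lemma}\label{lembox}
With overwhelming probability, if $O$ is $\Lambda$-regular, every $U\in H^1$ supported in $B_h$ with $b\cdot\nabla U=F+\dv_yg$ satisfies
$$\int G(U(\cdot,z))\,dz\lesssim r^{2\delta}h\,\cN,\qquad\cN=\kappa\|\nabla U\|^2+\kappa^{-1}\|g\|^2+h\|F\|^2 .$$
\end{lemma}
\begin{proof}
Fix the offset. For $0\le i<j\le N$ define forms on $H_i$ and on $H_j$ by
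$$S^+_{i,j}=\sum_{i\le n<j}M_n(T_{n,i}\cdot,T_{n,i}\cdot),\qquad S^-_{i,j}=\sum_{i\le n<j}q_n(T^*_{j,n+1}\cdot,T^*_{j,n+1}\cdot).$$
The first is a sum of martingale differences for increasing $n$, the second for decreasing $n$. By \eqref{Kb}, each term has operator norm $O(r^{-\eps}\theta^{1/2})$ and Hilbert--Schmidt norm $O(r^{-1-\eps}\theta^{1/2})$. Its $S^p$ norm for $p=2/\eps$ is thus $O(r^{-2\eps}\theta^{1/2})$. By \eqref{azuma}, with overwhelming probability,
\begin{equation}\label{Sb}
\|S^\pm_{i,j}\|_{op}\lesssim r^{-3\eps}\big(\theta(j-i)\big)^{1/2}\qquad\text{for all }i<j .
\end{equation}

Normalize $\cN=1$ and let $U_n=U(\cdot,z_n)$. The function $U$ solves either equation in \eqref{fb} with the source $F+\dv_y(g\mp\kappa\nabla_yU)$. Since $\dv b=0$, the energy estimate gives $\|U_n\|\lesssim1$. It also gives, for every family of disjoint intervals $[i,j)$,
\begin{equation}\label{var}
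\sum_{[i,j)}\big(\|U_j-T_{j,i}U_i\|^2+\|U_i-T_{j,i}^*U_j\|^2\big)\lesssim1 .
\end{equation}
For $i<l<j$ we have
$$S^+_{i,j}(U_i)-S^+_{i,l}(U_i)-S^+_{l,j}(U_l)=S^+_{l,j}(T_{l,i}U_i)-S^+_{l,j}(U_l).$$
Bisect $[0,N)$ repeatedly, down to single layers. By \eqref{Sb}, \eqref{var} and Cauchy--Schwarz, the right-hand sides of one generation add up to $O(r^{-3\eps}(\theta N)^{1/2})$. There are $O(\log N)$ generations. The same argument applies to $S^-$. Therefore
$$\Big|\sum_nM_n(U_n)\Big|+\Big|\sum_nq_n(U_{n+1})\Big|\lesssim r^{-4\eps}(\theta N)^{1/2}.$$
By \eqref{var}, the sum $\sum_n|q_n(T_nU_n)-q_n(U_{n+1})|$ obeys this bound too. Summing \eqref{LZ} with $f=U_n$, we obtain
$$r\sum_nG(U_n)\lesssim r^{\sigma-\delta-4\eps}h^{1/2}+r^{2\delta}h\lesssim r^{2\delta}h .$$

We now average over the offset. By Fubini's theorem and Markov's inequality, with overwhelming probability the offsets for which this bound fails have relative measure at most $r^{10}$. For those we use $G(U_n)\lesssim\|U_n\|^2\lesssim1$.
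\end{proof}

\begin{proof}[Proof of Proposition \ref{propsub}]
Take $a=\sigma/10$, and normalize $\|u\|+\|\cL u\|=1$. Then $\kappa\|\nabla u\|^2=-\langle u,\cL u\rangle\le1$, and $\kappa^3\|\nabla^2u\|^2\lesssim1$ by \eqref{H2}.

Let $x_0$ run over the points of $\frac h{10}\mathbb Z^3$ within distance $h$ of $O'$. Choose $r_*$, independently of $\kappa$, so small that outside an event of probability $\eps_0$ Lemma \ref{lembox} holds at all these centers and at all dyadic $r\le r_*$ with $\kappa\le r^{2-\sigma}$. We claim that then
\begin{equation}\label{LP}
\|R\nabla\phi_R*u\|^2\lesssim r^{2\delta}\qquad\text{for all dyadic }r\le1 .
\end{equation}
This is trivial for $r>r_*$. If $\kappa>r^{2-\sigma}$, it follows from $R^2\|\nabla u\|^2\le R^2/\kappa\le r^{\sigma-2\delta}$.

In the remaining case, apply Lemma \ref{lembox} to $U=\zeta\tilde u$. Here $\tilde u$ is given by Lemma \ref{lemred}, and $\zeta$ is a cutoff equal to $1$ on $B_{h/2}$ and supported in $B_h$. We have
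$$b\cdot\nabla U=\big(\zeta\cL u+\tilde u\,b\cdot\nabla\zeta-g\cdot\nabla_y\zeta\big)+\dv_y(\zeta g),$$
so by \eqref{red}
$$h\cN\lesssim\int_{B_h}\big(u^2+|\cL u|^2+\kappa|\nabla u|^2+\kappa^3|\nabla^2u|^2\big).$$
Now use \eqref{hor}, \eqref{ver} and $|\tilde u-u|\lesssim\kappa|\nabla u|$, and sum over the centers. This proves \eqref{LP}.

The scales $R$ form a geometric sequence and $\hat\phi(0)=1$. By Plancherel's theorem, \eqref{LP} implies \eqref{sub} with $\beta=\delta/2$.
\end{proof}

\section{The diffusion coefficient}\label{s4}
We first show that, where $\omega\ne0$, bounded functions with small dissipation are nearly constant. We then deduce Theorem \ref{thmD}. Define
$$\cK(O,\eta)=\big\{u\in H^2_{loc}(O):\ |u|\le1,\ \ \kappa\|\nabla u\|_O^2+\|\cL u\|_O^2\le\eta^2\big\}.$$

\subsection{Absence of walls}
\begin{proposition}\label{propwall}
Let $O'\Subset O$ be bounded open sets with $O'$ connected, and let $\Lambda\ge1$, $\eps_0>0$. There is $\eta>0$ such that for each $\kappa\le\eta$, outside an event of probability $\eps_0$, if $O$ is $\Lambda$-regular then
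$$\inf_{c\in\R}\|u-c\|_{O'}\le\eps_0\qquad\text{for all }u\in\cK(O,\eta).$$
\end{proposition}

The proof uses two lemmas. The first says that small dissipation is preserved by composition.

\begin{lemma}\label{lemcomp}
Let $\Phi:\R\to[-1,1]$ be smooth with bounded derivatives. Suppose $u\in H^1(O)\cap H^2_{loc}(O)$ and $\kappa\|\nabla u\|_O^2+\|\cL u\|_O^2\le\eta^2\le1$. Then there is $u^\Phi\in\cK(O,C\sqrt\eta)$ with $\|u^\Phi-\Phi(u)\|_O\le C\sqrt\eta$, where $C=C(\Phi,O)$.
\end{lemma}
\begin{proof}
The function $\cL\Phi(u)=\Phi'(u)\cL u+\kappa\Phi''(u)|\nabla u|^2$ has $L^1$ norm $O(\eta)$. Let $w\in H^1_0(O)$ solve $(1-\cL)w=\cL\Phi(u)$, and put $u^\Phi=\Phi(u)+w$. Then $(1-\cL)u^\Phi=\Phi(u)$, so $|u^\Phi|\le1$ by the maximum principle, and $\cL u^\Phi=w$. Testing with $w$ and using $|w|\le2$ gives $\|w\|^2+\kappa\|\nabla w\|^2\lesssim\eta$.
\end{proof}

The second improves \eqref{LP}. In the rest of this subsection we use the setting of Section \ref{ss31} with the smaller exponent $a=\beta\sigma/48$.

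\begin{lemma}\label{lemimp}
Fix $C_*$. Let $\kappa\le r^{30}$ and $B_{8h}\subset O'$. With overwhelming probability, if $O$ is $\Lambda$-regular and \eqref{sub} holds, then every $u\in\cK(O,r^{30})$ satisfies
\begin{equation}\label{imp}
\|R\nabla\phi_R*u\|^2_{B_{h/4}}\lesssim r^{1+\frac34\sigma}+r^{2\delta}\sup_{|e|\le3R}\|u(\cdot+e)-u\|^2_{B_{6h}} .
\end{equation}
\end{lemma}
\begin{proof}
Fix the offset. The region $Q^-=\D_{4h}\times(-4h,-2h)$ meets no eddy, so the field there is determined by $\mathcal G$. We may assume \eqref{sub} for functions supported in $Q^-$. Let $Q_0^-=\D_{7h/2}\times(-\frac72h,-\frac52h)$.

\emph{Step 1. There is a $\mathcal G$-measurable finite subset of $\cK(Q^-,r^{30})$, with at most $\exp(r^{-\sigma/6})$ elements, which is $O(r^{10})$-dense in the norm $\|\cdot\|_{Q_0^-}$.}

We follow the iteration by which Kleiner \cite{Kle10} bounds the dimension of spaces of harmonic functions. Let $m=\lceil10/a\rceil$ and $\zeta_0=1_{Q^-}$. Take smooth cutoffs $\zeta_1,\dots,\zeta_m$ at scale $h$, with $\zeta_{i-1}=1$ on the support of $\zeta_i$ and $\zeta_m=1$ on $Q^-_0$. Record the averages of $\zeta_1u,\dots,\zeta_mu$ over the cubes of a grid of mesh $h^{2/\beta}$, rounded to precision $r^{10}$. Since $h^{-6/\beta}=r^{-\sigma/8}$, there are at most $\exp(r^{-\sigma/6})$ possible records. Keep one function for each record that occurs.

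Let $w$ be the difference of two functions with the same record. The fractional Poincar\'e inequality on the cubes and \eqref{sub} give
$$\|\zeta_iw\|\lesssim h^2\|\zeta_iw\|_{H^\beta}+r^{10}\lesssim h\|\zeta_{i-1}w\|+r^{10}.$$
Hence $\|\zeta_mw\|\lesssim h^m+r^{10}\lesssim r^{10}$.

\emph{Step 2. Adapted approximations.}
Given $u$, let $u^\circ$ be a closest element of this finite set, and let $\tilde u,g$ be as in Lemma \ref{lemred}. Let $\zeta(z)$ increase from $0$ to $1$ across $(-\frac72h,-\frac52h)$, with $\zeta'\lesssim1/h$. Let $f$ solve
$$b\cdot\nabla f-\kappa\Delta_yf=b_3\zeta'u^\circ\quad\text{in }Q,$$
with zero values at the bottom and on the side. By the maximum principle $|f|\le\zeta\le1$. The difference $w=\zeta\tilde u-f$ solves
$$b\cdot\nabla w-\kappa\Delta_yw=\zeta\cL u+\dv_y(\zeta g-\kappa\zeta\nabla_y\tilde u)+b_3\zeta'(\tilde u-u^\circ).$$

Let $\vartheta$ be a smooth nonincreasing function of $(|y|+z/100)/h$, equal to $1$ below $3.1$ and to $0$ above $3.4$. By \eqref{flat}, $b\cdot\nabla\vartheta\le0$. We test with $\vartheta^2w$ and use \eqref{H2}, \eqref{red} and Step 1. For $z\ge-2h$ this yields
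$$\|w(\cdot,z)\|^2_{\D_{3h}}\lesssim\kappa h^{-2}+r^{20}h^{-1}\lesssim r^{18}.$$
Thus $f_n^+=T_{n,0}f(\cdot,z_0)$ satisfies
\begin{equation}\label{appr}
|f_n^+|\le1,\qquad\|f^+_n-\tilde u(\cdot,z_n)\|_{\D_{3h}}\lesssim r^9 .
\end{equation}
The initial value $f_0^+$ belongs to a $\mathcal G$-measurable list of at most $\exp(r^{-\sigma/6})$ functions. The same construction, started from the top of $Q$, gives functions $f_n^-=T^*_{N,n}f_N^-$ with the same properties.

\emph{Step 3. Concentration.}
Fix $f_0^+$ in its list. Then $f_n^+$ depends only on the layers below $n$. Write $M_n(f_n^+)$ as a double integral and split the $y$-integral into $O(R^{-2})$ squares of side $R$. Given the lower layers, each piece is centered, is $O(r^{1+\gamma}R)$ by \eqref{Kb}, and depends only on the eddies within distance $5R$ of its square. So the pieces fall into a bounded number of families of independent variables.

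By the inequalities of Hoeffding and H\"older, $M_n(f_n^+)$ is conditionally sub-Gaussian with variance parameter $O(r^{2+2\gamma})$. The same holds for $q_n(f^-_{n+1})$, given the higher layers. Each of the two sums over $n$ therefore exceeds $r^{\frac12+\gamma-\frac\sigma8}$ in absolute value with probability at most $2\exp(-cr^{-\sigma/4})$. By a union bound, with overwhelming probability this happens for no element of either list.

\emph{Step 4. Conclusion.}
Sum \eqref{LZ} with $f=f_n^+$, noting that $T_nf_n^+=f^+_{n+1}$. By \eqref{appr} we may replace $q_n(f_{n+1}^+)$ by $q_n(f_{n+1}^-)$, and $f_n^+$ by $\tilde u(\cdot,z_n)$ in $G$ and $\mathcal O$, at a total cost $O(r^8)$. After multiplying by $r/\theta$ we get
$$r\sum_nG(\tilde u(\cdot,z_n))\lesssim r^{1+\frac78\sigma-\eps-2\delta}+r^{2\delta}\,r\sum_n\mathcal O(\tilde u(\cdot,z_n)).$$
Here $\eps+2\delta\le\sigma/8$. Average over the offset as in Lemma \ref{lembox}, using $\|\tilde u(\cdot,z)\|_{\D_{3h}}\lesssim1$ from Step 2 for the exceptional offsets. Then \eqref{hor}, \eqref{ver} and $\|\tilde u-u\|_Q\lesssim r^{30}$ give \eqref{imp}.
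\end{proof}

\begin{proof}[Proof of Proposition \ref{propwall}]
Suppose the statement fails along sequences $\kappa_j\le\eta_j\to0$. Choose $C_*$ from Proposition \ref{propsub} with $\eps_0/4$. Choose $r_*$ so small that the exceptional probabilities in Lemma \ref{lemimp}, summed over dyadic $r\le r_*$ and over admissible centers in $\frac h{10}\mathbb Z^3$, are below $\eps_0/4$.

For each $j$ we can then select one realization of the field with the following properties for $\kappa=\kappa_j$. The set $O$ is $\Lambda$-regular and \eqref{sub} holds. The bound \eqref{imp} holds at all admissible centers whenever $\kappa_j^{1/30}\le r\le r_*$. Finally, some $u_j\in\cK(O,\eta_j)$ is at distance more than $\eps_0$ from the constants in $L^2(O')$.

By \eqref{sub} applied to cutoffs of $u_j$, a subsequence converges in $L^2(O')$ to a nonconstant function $u$. Let $\Phi$ be as in Lemma \ref{lemcomp} and put $U=\Phi(u)$. For fixed $r$, the functions $u_j^\Phi$ eventually belong to $\cK(O,r^{30})$, and they converge to $U$. So $U$ satisfies \eqref{imp} for all dyadic $r\le r_*$, with constants independent of $\Phi$.

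Suppose that $U\in H^s_{loc}(O')$ for some $s\in[0,\frac12]$. The supremum in \eqref{imp} is at most $CR^{2s}$ times the squared $H^s(B_{7h})$ norm, and these balls have bounded overlap. For open sets $O_1\Subset O_2\Subset O'$ and small $r$, summation over $O(h^{-3})$ centers gives
$$\|R\nabla\phi_R*U\|_{O_1}^2\lesssim R^{1+\sigma/2}+R^{2s+2\delta}\|U\|^2_{H^s(O_2)} .$$
Hence $U\in H^{s'}_{loc}(O')$ for every $s'<\min(s+\delta,\frac12+\frac\sigma4)$.

Starting from $s=0$, finitely many such steps bound $U$ in $H^{s_*}_{loc}(O')$ for some $s_*>\frac12$, uniformly in $\Phi$. It follows that $1_{\{u>c\}}\in H^{s_*}_{loc}(O')$ for every $c$. An indicator function of this regularity is continuous on almost every line, and so is constant on the connected set $O'$. Thus $u$ is constant, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thmD}}
Since $D(\kappa)\ge\kappa$, it is enough to treat small $\kappa$. For $\tau\in(0,\frac14)$ let $\mu_u(x)$ be the smallest median of $u$ on $B(x,\tau)$. Call an edge $(x,x')$ of $\mathbb Z^3$ \emph{good} if every solution of $\cL u=0$ in $B(x,2)$ satisfies
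\begin{equation}\label{good}
|\mu_u(x)-\mu_u(x')|^2\le M\kappa\|\nabla u\|^2_{B(x,2)} .
\end{equation}
We claim that for each $p<1$ there are $\tau$ and $M$ such that, for all small $\kappa$, each edge is good with probability at least $p$.

By Lemma \ref{lemzero}(ii), almost surely $\omega$ has no zero on the segment $[x,x']$. So for suitable $\tau$ and $\Lambda$, its $2\tau$-neighborhood $O$ is $\Lambda$-regular with probability at least $\frac{1+p}2$. Let $O'$ be its $\tau$-neighborhood.

Suppose that \eqref{good} fails for $u$. After an affine change of $u$, the two medians are $-1$ and $1$, and $\kappa\|\nabla u\|_O^2\le4/M$. Apply Lemma \ref{lemcomp} with $\Phi=-1$ on $(-\infty,-1]$ and $\Phi=1$ on $[1,\infty)$. We obtain an element of $\cK(O,CM^{-1/4})$ whose distance from the constants in $L^2(O')$ is at least $|B(0,\tau)|^{1/2}-CM^{-1/4}$. By Proposition \ref{propwall}, for large $M$ and small $\kappa$, the probability that such an element exists while $O$ is $\Lambda$-regular is at most $\frac{1-p}2$. This proves the claim.

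The good edges have a fixed finite range of dependence. For $p$ close to $1$ they dominate Bernoulli bond percolation with parameter $\frac34$, by \cite{LSS97}. By \cite[Lemma 11.22]{Gri99}, there is $c>0$ such that, with probability tending to $1$, the square $\{0,\dots,n\}^2\times\{0\}$ has $cn$ edge-disjoint good crossings in the direction $e_1$. We conclude with the argument used in \cite{CC86} for resistor networks.

Fix $\kappa$ and let $\mu=\mu_{u_*}$. The increments of $\mu(x)-x_1$ are stationary, integrable and centered. By the ergodic theorem along the axes, $\E|\mu(x)-\mu(0)-x_1|=o(|x|)$. Hence, with probability tending to $1$, $\mu$ increases by at least $n/2$ along at least half of the crossings. On this event
$$\Big(\frac{cn^2}4\Big)^2\le\Big(\sum|\mu(x)-\mu(x')|\Big)^2\le4n^2\sum|\mu(x)-\mu(x')|^2,$$
where the sums run over the good edges of the square. By \eqref{good} and \eqref{defD}, the last sum has expectation at most $CMn^2D(\kappa)$. Letting $n\to\infty$ gives $D(\kappa)\gtrsim c^2/M$. \qed

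\section{Convergence}\label{s5}
We first prove convergence for as long as the velocity keeps pointing into a fixed half-space. We then use Proposition \ref{propsub} to obtain Theorem \ref{thmC}.

\subsection{The eddies seen from the particle}
For a unit vector $e$ let $\Gamma(e,\Lambda)=\{V\in\R^3:V\cdot e>1/\Lambda,\ |V|<\Lambda\}$.

\begin{proposition}\label{proploc}
Let $\Gamma=\Gamma(e,\Lambda)$ and $t>0$. Let $F$ be bounded and continuous on $C([0,t],\R^3)^2$, with $F(X,V)=0$ unless $V_s\in\Gamma$ for all $s\le t$. Then for $g\in C_c(\R^3)$ the random variables
$$Z_\kappa=\int g(x)\,\mathbf E_x^\kappa F(X,\omega(X))\,dx$$
converge in $L^2(\mathbb P)$ as $\kappa\to0$.
\end{proposition}
\begin{proof}
We may assume that $e=e_3$, that $|F|\le1$ and that $g$ is a probability density. Let $\mathcal F_K=\sigma(W_k:k<K)$. The proposition follows from the two steps below.

\emph{Step 1. $\lim_{K\to\infty}\limsup_{\kappa\to0}\E\operatorname{Var}(Z_\kappa|\mathcal F_K)=0$.}

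By Girsanov's theorem, the density of $\mathbf P^\kappa_x$ on $[0,t]$ with respect to the law without drift depends on $\omega$ only along the path. So does $F(X,\omega(X))$. Given $\mathcal F_K$, the restrictions of $\omega$ to two paths at distance more than $2\ell_K$ are independent.

Write $\E(Z_\kappa^2|\mathcal F_K)$ and $\E(Z_\kappa|\mathcal F_K)^2$ as integrals over pairs of paths. The pairs at distance more than $2\ell_K$ contribute equally to both. Taking $F=1$ shows that the other pairs carry the same mass in both. Therefore $\E\operatorname{Var}(Z_\kappa|\mathcal F_K)$ is at most twice the probability that the traces of two particles $X,X'$, started independently from $g$ in the same field, come within distance $2\ell_K$.

Fix $\omega$ and put $\ell=\ell_K$. Up to a probability that vanishes with $\kappa$, this event forces $|X_{i\ell}-X'_{j\ell}|\le C(\omega)\ell$ for some integers $i,j\le t/\ell$. By incompressibility, $X'_{j\ell}$ has density at most $\|g\|_\infty$. So the probability is at most
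\begin{equation}\label{meet}
C(\omega)\,\ell^{-2}\ell^3+o(1)\qquad\text{as }\kappa\to0 .
\end{equation}
Dominated convergence completes this step.

\emph{Step 2. For fixed $K$, $x$ and $\omega_{<K}$, the average of $\mathbf E_x^\kappa F$ over the remaining noise converges.}

Take $x=0$. For $k\ge K$ and $n\in\mathbb Z$, let $\xi_{k,n}$ be the part of $\omega_k$ generated by the noise in $\{(n+1)\ell_k\le z<(n+2)\ell_k\}$. These fields are independent, and their laws are invariant under horizontal translations. The field $\xi_{k,n}$ is supported in $\{n\ell_k\le z\le(n+3)\ell_k\}$.

Stop $X$ when its height is first at least $n\ell_k$, or at time $t$ if that comes earlier. Let $Y_{k,n}$ be its horizontal position at that time, and set
\begin{equation}\label{shift}
\tilde\xi_{k,n}(y,z)=\xi_{k,n}(y+Y_{k,n},z).
\end{equation}
Then $\tilde\xi$ \emph{has the same law as $\xi$, for every $\kappa$}. Indeed, in a finite family of indices choose $(k,n)$ with the largest level $n\ell_k$. All the shifts of the family are determined by $B$ and by the field below this level, so they do not involve $\xi_{k,n}$. Thus $\tilde\xi_{k,n}$ has the law of $\xi_{k,n}$ and is independent of the other members of the family. Now use induction on the size of the family.

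The laws of $(X,\omega,\xi,\tilde\xi)$ are tight as $\kappa\to0$. Under any limit law we have $\dot X=\omega(X)$, and $\tilde\xi$ has the law of $\xi$. Let $t_*$ be the exit time of $\omega(X)$ from $\Gamma$, capped at $t$. Before $t_*$ the height increases strictly, so $X$ is the graph of a $C^1$ function $y(z)$. For the same reason, \eqref{shift} passes to the limit for all levels below the height of $X_{t_*}$. Hence, before $t_*$, we have $y(0)=0$, $y'=V_\perp/V_3$ and $V\in\Gamma$, where
\begin{equation}\label{delay}
V(z)=\omega_{<K}(y(z),z)+\sum_{k\ge K}\sum_n\tilde\xi_{k,n}\big(y(z)-y(n_+\ell_k),\,z\big).
\end{equation}

This delay equation has at most one maximal solution. Suppose two solutions $y,\bar y$ agree up to height $z_*$, and let $d(z)=\sup_{[0,z]}|y'-\bar y'|$. For each $k$, at most three terms in \eqref{delay} are nonzero, and for them $0\le z-n_+\ell_k\le3\ell_k$. Their arguments for $y$ and for $\bar y$ therefore differ by at most $\min(3\ell_k,z-z_*)\,d(z)$. As in \eqref{shell}, almost surely $|\nabla\tilde\xi_{k,n}|\le C(1+k)\ell_k^{\alpha-1}$ on bounded sets. Consequently
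$$d(z)\le C\Big(z-z_*+\sum_k(1+k)\ell_k^{\alpha-1}\min(\ell_k,z-z_*)\Big)d(z)\le C(z-z_*)^{\alpha/2}d(z).$$
So the solutions also agree a little beyond $z_*$, which proves uniqueness.

Time is recovered from $dz/V_3$. Hence $F(X,\omega(X))$ is the same function of $\tilde\xi$ under every limit law. All limit laws therefore give it the same expectation.
\end{proof}

\subsection{The proof of Theorem \ref{thmC}}
For $\lambda>0$ and $f\in C_c^\infty(\R^3)$ let $u_\kappa=\int_0^\infty e^{-\lambda t}P^\kappa_tf\,dt$. For given $\omega$, these functions are bounded in $L^1\cap L^\infty$. Their $L^1$ tails are small uniformly in $\kappa\le1$, by tightness of the adjoint diffusion. Since $\cL u_\kappa=\lambda u_\kappa-f$, Caccioppoli's inequality bounds $\kappa|\nabla u_\kappa|^2$ in $L^1_{loc}$. Thus $\cL(\zeta u_\kappa)$ is bounded in $L^2$ for every cutoff $\zeta$.

\begin{lemma}\label{lemres}
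As $\kappa\to0$, $u_\kappa$ converges in $L^2(\R^3)$, in probability.
\end{lemma}
\begin{proof}
Otherwise there are $\kappa_j,\kappa_j'\to0$ and $\eps_0>0$ such that $\|u_{\kappa_j}-u_{\kappa'_j}\|>\eps_0$ with probability at least $2\eps_0$, for all $j$.

Apply Proposition \ref{proploc} with $F=f'(X_t)\min_s\Theta(V_s)$. Here $f'\in C_c(\R^3)$, and $\Theta\ge0$ is continuous, equal to $1$ on $\Gamma(e,\Lambda)$ and zero outside $\Gamma(e,2\Lambda)$. Let all the parameters run over countable dense sets. After passing to a subsequence, the following holds almost surely. Every point of $\{\omega\ne0\}$ lies in a ball $B$ such that, for all small rational $t$,
\begin{equation}\label{weak}
1_BP_t^{\kappa_j}\ \text{and}\ 1_BP_t^{\kappa'_j}\ \text{converge weakly to the same operator }\Pi_t\text{ on }L^2 .
\end{equation}

Next apply Proposition \ref{propsub} to a countable family of triples $(O',O,\Lambda)$, made of rational balls and integers, with exceptional probabilities of total sum $\eps_0/2$. With positive probability there are infinitely many $j$ for which $\|u_{\kappa_j}-u_{\kappa_j'}\|>\eps_0$ and none of the exceptional events for $\kappa_j$ or $\kappa_j'$ occurs. Fix such a field. Along these $j$, both sequences are bounded in $H^\beta_{loc}(\{\omega\ne0\})$. The zero set of $\omega$ is Lebesgue null. So along a further subsequence they converge in $L^2(\R^3)$, and the difference $w$ of the two limits is nonzero.

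Pass to the limit in
$$u_\kappa=e^{-\lambda t}P_t^\kappa u_\kappa+\int_0^te^{-\lambda s}P_s^\kappa f\,ds,$$
using \eqref{weak} and the equicontinuity of $s\mapsto P_s^\kappa f$. We get $w=e^{-\lambda t}\Pi_tw$ on $B$. Since $\Pi_t$ preserves positivity, $e^{\lambda t}|w|\le\Pi_t|w|$ on $B$. For $\varphi\in C_c^\infty(B)$ we have $(P^\kappa_t)^*\varphi=\varphi+t(\kappa\Delta\varphi-\omega\cdot\nabla\varphi)+o(t)$ in $L^2$, uniformly in $\kappa\le1$. Letting $t\to0$ and using a partition of unity, we find
$$\lambda\int\varphi\,|w|\le-\int|w|\,\omega\cdot\nabla\varphi\qquad\text{for all }0\le\varphi\in C_c^\infty(\{\omega\ne0\}).$$
Since $w$ is bounded, the cutoffs of Lemma \ref{lemzero}(i) extend this to all $0\le\varphi\in C_c^\infty(\R^3)$. Finally let $\varphi$ increase to $1$. As $w\in L^1$ and $\omega$ grows sublinearly, the right-hand side tends to zero. So $w=0$, a contradiction.
\end{proof}

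\begin{proof}[Proof of Theorem \ref{thmC}]
\emph{Parts (i) and (ii).} By Lemma \ref{lemres}, every sequence $\kappa\to0$ has a subsequence along which the resolvents almost surely converge strongly. The limit does not depend on the sequence. It has dense range, because $\|\lambda u_\kappa-f\|\le\|\cL f\|/\lambda$. The Trotter--Kato theorem gives strong convergence of $P_t^\kappa$ to a strongly continuous semigroup $P_t$. By tightness of the diffusion and of its adjoint, $P_t$ is Markov and preserves Lebesgue measure.

The Markov property now shows that $\mathbf E^\kappa_x\prod_if_i(X_{t_i})$ converges in $L^2(dx)$, in probability, for $f_i\in C_c(\R^3)$. By tightness and the Stone--Weierstrass theorem, $\mathbf E_x^\kappa F(X-x)$ converges in $L^1_{loc}(dx)$, in probability, for every bounded continuous $F$. By stationarity,
$$\E\big|\mathbf E_x^\kappa F(X-x)-\mathbf E_x^{\kappa'}F(X-x)\big|$$
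does not depend on $x$. So convergence holds at each fixed $x$. This proves (i) and (ii).

\emph{Part (iii).} Since $\omega$ is continuous, the limit paths solve $\dot X=\omega(X)$. For $|f|\le1$, the function $u=\int_0^sP^\kappa_{s'}f\,ds'$ satisfies $|u|\le s$ and $|\cL u|\le2$. By Proposition \ref{propsub} and Fatou's lemma, for each rational ball $B\Subset\{\omega\neq0\}$ the best constant in \eqref{sub} near $B$ is almost surely bounded along a subsequence of any given sequence $\kappa\to0$. Hence, almost surely,
\begin{equation}\label{comp}
\Big\{\int_0^sP_{s'}f\,ds':\ |f|\le1\Big\}\quad\text{is precompact in }L^2(B).
\end{equation}

Fix $t>0$ and a point where $\omega\ne0$. There are a small rational ball $B$ containing it, a plane, and $s>0$, such that every integral curve from $B$ first meets the plane at a time in $(s,t)$. Let $Y\in\R^2$ be the point of first contact, and put $f_p(x)=\mathbf E_xe^{ip\cdot Y}$ for $p\in\R^2$, with the integrand set to zero if there is no contact. By the Markov property $f_p=P_{s'}f_p$ on $B$ for $s'\le s$. By \eqref{comp}, the family $(f_p)$ is precompact in $L^2(B)$.

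Let $\operatorname{Av}$ denote the limit of averages over $p\in[-L,L]^2$ as $L\to\infty$. By \eqref{meet}, two independent paths from almost any pair of starting points do not meet. So for $g\in L^2(B)$,
$$\operatorname{Av}|\langle g,f_p\rangle|^2=\iint\overline{g(x)}g(x')\,\mathbf P_x\otimes\mathbf P_{x'}(Y=Y')\,dx\,dx'=0 .$$
By precompactness it follows that
$$0=\operatorname{Av}\|f_p\|_B^2=\int_B\mathbf P_x\otimes\mathbf P_x(Y=Y')\,dx .$$
Thus, for almost every $x$, the law of $X|_{[0,t]}$ has no atoms. Stationarity gives the same statement almost surely for each fixed $x$, and it suffices to consider rational $t$.
\end{proof}

\appendix
\section{The zeros of the field}
\begin{lemma}\label{lemzero}
\begin{enumerate}
\item[(i)] Let $\alpha>\frac14$. Almost surely there are smooth $\chi_k:\R^3\to[0,1]$ with the following properties on every bounded set: $\chi_k$ vanishes near $\{\omega=0\}$ for large $k$, $\chi_k\to1$ almost everywhere, and $\int|\omega||\nabla\chi_k|\to0$.
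\item[(ii)] Let $\alpha\ge\frac13$. Almost surely $\omega$ has no zero on a given segment.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Fix $\gamma\in(\frac14,\alpha)$. Put $\chi_k=\Theta(|\omega_{<k}|/\ell_k^\gamma)$, where $\Theta$ is smooth, $\Theta=0$ on $[0,1]$ and $\Theta=1$ on $[2,\infty)$. By \eqref{shell}, for large $k$ we have $|\omega-\omega_{<k}|\le\frac12\ell_k^\gamma$ and $|\nabla\omega_{<k}|\le\ell_k^{\gamma-1}$. This gives the first two properties, and
$$|\omega||\nabla\chi_k|\lesssim\ell_k^{\gamma-1}1_{\{|\omega_{<k}|\le2\ell_k^\gamma\}} .$$
The density of $\omega_{<k}(x)$ is bounded uniformly in $k\ge1$. So the right-hand side has expectation $O(\ell_k^{4\gamma-1})$, which is summable.

(ii) We use Talagrand's covering argument \cite{Tal98}; see also \cite{DMX17}. Let $S$ be a unit segment. For a subinterval $I$, summation over $k$ gives $\E(\osc_I\omega)^6\lesssim|I|^{6\alpha}\le|I|^2$.

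Fix $\eps_0>0$ and $x\in S$, and let $I_j$ be the dyadic interval of length $2^{-j}$ containing $x$. The probability that $\osc_{I_j}\omega\le\eps_0|I_j|^{1/3}$ is bounded below uniformly in $j$. Indeed, for large $m$ the terms $\omega_k$ with $|k-j|>m$ contribute less than half of this amount with probability at least $\frac12$. By scaling, each of the other terms is as small as we wish with a probability bounded below. The event $\{\liminf_j|I_j|^{-1/3}\osc_{I_j}\omega\le\eps_0\}$ thus has positive probability. It is a tail event for $(W_k)$, so it is almost sure.

Cover $S$ by the maximal dyadic intervals of length at least $2^{-j}$ on which $\osc_I\omega\le2\eps_0|I|^{1/3}$, and by the remaining intervals of length $2^{-j}$. The volume of the image of $S$ satisfies
$$\E|\omega(S)|\lesssim\eps_0^3+\sum_{|I|=2^{-j}}|I|\,\mathbb P(I\text{ remains})^{1/2}.$$
The sum tends to zero as $j\to\infty$. Hence $\omega(S)$ is almost surely Lebesgue null. In particular there is a deterministic $V\in\R^3$ such that $\omega+V$ almost surely has no zero on $S$.

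Add to $W_0$ the function $\frac12V\times x$, cut off outside a large ball. This adds $V$ to $\omega$ on $S$. By the Cameron--Martin theorem, the laws of $\omega$ and $\omega+V$ on $S$ are equivalent, and the claim follows.
\end{proof}

\begin{thebibliography}{BBDM26}
\bibitem[ABK24]{ABK24} S. Armstrong, A. Bou-Rabee, T. Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115.
\bibitem[ABK26]{ABK26} S. Armstrong, A. Bou-Rabee, T. Kuusi. Superdiffusion and anomalous regularization in self-similar random incompressible flows. arXiv:2601.22142.
\bibitem[AM91]{AM91} M. Avellaneda, A. Majda. An integral representation and bounds on the effective diffusivity in passive advection by laminar and turbulent flows. \emph{Comm. Math. Phys.} 138, 1991.
\bibitem[AV25]{AV25} S. Armstrong, V. Vicol. Anomalous diffusion by fractal homogenization. \emph{Ann. PDE} 11, 2025.
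\bibitem[BBDM26]{BBDM26} M. Bagnara, D. Boutros, C. De Lellis, S. Mayboroda. Regularity thresholds for anomalous dissipation and related phenomena in passive scalars. arXiv:2603.11466.
\bibitem[BCL94]{BCL94} K. Ball, E. Carlen, E. Lieb. Sharp uniform convexity and smoothness inequalities for trace norms. \emph{Invent. Math.} 115, 1994.
\bibitem[BGK98]{BGK98} D. Bernard, K. Gaw\c edzki, A. Kupiainen. Slow modes in passive advection. \emph{J. Stat. Phys.} 90, 1998.
\bibitem[CC86]{CC86} J. T. Chayes, L. Chayes. Bulk transport properties and exponent inequalities for random resistor and flow networks. \emph{Comm. Math. Phys.} 105, 1986.
\bibitem[CCS23]{CCS23} M. Colombo, G. Crippa, M. Sorella. Anomalous dissipation and lack of selection in the Obukhov--Corrsin theory of scalar turbulence. \emph{Ann. PDE} 9, 2023.
\bibitem[CHR26]{CHR26} M. Colombo, E. Hess-Childs, K. Rowan. Effective Lagrangian regularity and the uniqueness threshold for random H\"older velocity fields. arXiv:2608.05931.
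\bibitem[DMX17]{DMX17} R. Dalang, C. Mueller, Y. Xiao. Polarity of points for Gaussian random fields. \emph{Ann. Probab.} 45, 2017.
\bibitem[Feh23]{Feh23} B. Fehrman. Large-scale regularity in stochastic homogenization with divergence-free drift. \emph{Ann. Appl. Probab.} 33, 2023.
\bibitem[FP96]{FP96} A. Fannjiang, G. Papanicolaou. Diffusion in turbulence. \emph{Probab. Theory Related Fields} 105, 1996.
\bibitem[FP97]{FP97} A. Fannjiang, G. Papanicolaou. Convection-enhanced diffusion for random flows. \emph{J. Stat. Phys.} 88, 1997.
\bibitem[GGM24]{GGM24} L. Galeati, F. Grotto, M. Maurelli. Anomalous regularization in Kraichnan's passive scalar model. Preprint, 2024.
\bibitem[Gri99]{Gri99} G. Grimmett. \emph{Percolation}, second edition. Springer, 1999.
\bibitem[Kle10]{Kle10} B. Kleiner. A new proof of Gromov's theorem on groups of polynomial growth. \emph{J. Amer. Math. Soc.} 23, 2010.
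\bibitem[KLO12]{KLO12} T. Komorowski, C. Landim, S. Olla. \emph{Fluctuations in Markov Processes}. Springer, 2012.
\bibitem[KP79]{KP79} H. Kesten, G. Papanicolaou. A limit theorem for turbulent diffusion. \emph{Comm. Math. Phys.} 65, 1979.
\bibitem[Kra70]{Kra70} R. Kraichnan. Diffusion by a random velocity field. \emph{Phys. Fluids} 13, 1970.
\bibitem[LR02]{LR02} Y. Le Jan, O. Raimond. Integration of Brownian vector fields. \emph{Ann. Probab.} 30, 2002.
\bibitem[LSS97]{LSS97} T. Liggett, R. Schonmann, A. Stacey. Domination by product measures. \emph{Ann. Probab.} 25, 1997.
\bibitem[LZ88]{LZ88} T. Lyons, W. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158, 1988.
\bibitem[Pin94]{Pin94} I. Pinelis. Optimum bounds for the distributions of martingales in Banach spaces. \emph{Ann. Probab.} 22, 1994.
\bibitem[Tal98]{Tal98} M. Talagrand. Multiple points of trajectories of multiparameter fractional Brownian motion. \emph{Probab. Theory Related Fields} 112, 1998.
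\bibitem[Tay22]{Tay22} G. I. Taylor. Diffusion by continuous movements. \emph{Proc. London Math. Soc.} 20, 1922.
\bibitem[Ver80]{Ver80} A. Veretennikov. On strong solutions and explicit formulas for solutions of stochastic integral equations. \emph{Mat. Sb.} 111, 1980.
\bibitem[YY24]{YY24} H. Yang, Z. Yang. Weak coupling limit of a Brownian particle in the curl of the 2D GFF. arXiv preprint, May 2024.
\end{thebibliography}

\end{document}
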